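\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rp}{\mathbb{R}_{\geq 0}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\textit{Step #1}}\ }
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
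\numberwithin{equation}{section}

\begin{document}

\title{Hamilton-Jacobi equations for the measurement-induced phase transition in all-to-all Clifford circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace*{-1.2cm}

\begin{abstract}
We study a system of $N$ qudits of fixed prime dimension that starts in the maximally mixed state and evolves under single-qudit measurements and random Clifford gates between random pairs. We prove that it undergoes a purification transition, and we locate the transition exactly. For qubits with a full layer of gates at each step, the critical measurement probability is $p_c=3/8$. In the limit of large $N$, the entropy per qudit decays exponentially in the depth $T$ above $p_c$, is of order $T^{-5}$ at $p_c$, and converges to a constant of order $(p_c-p)^{5/2}$ below $p_c$. The same statements hold in continuous time. They follow from an exact formula for the limit entropy, which we derive from a Hamilton-Jacobi equation posed on a set of non-negative measures. The non-linearity of this equation is not convex, but it is monotonic, so no boundary condition is needed.
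\end{abstract}

\section{Introduction and main results}

A quantum system that is repeatedly scrambled and measured is expected to have two phases \cite{LCF,SRN}. When measurements are frequent, a mixed initial state is quickly purified. When they are rare, the dynamics hides an extensive amount of information from them, and the entropy stays proportional to the size of the system. Gullans and Huse \cite{GH} observed this purification transition numerically in random Clifford circuits, both on a line and with all-to-all interactions. Nahum, Roy, Skinner and Ruhman \cite{NRSR} then argued that, since an all-to-all circuit is locally a tree, its critical point should be that of a recursion on this tree. The entropy is not a local quantity, however. To our knowledge, it has remained open to prove such an identification, or to compute the residual entropy, for random two-qudit gates at a fixed local dimension. We solve both problems for Clifford gates. Our method comes from the work of Dominguez and Mourrat \cite{DM} on Hamilton-Jacobi equations for statistical inference on sparse graphs.

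We begin with the model. Fix a prime $q$, a gate density $g\in(0,1]$ and a measurement probability $p\in[0,1)$. An even number $N$ of qudits of dimension $q$ are prepared in the maximally mixed state. One step of the circuit consists of two operations.
\begin{enumerate}
\item The qudits are paired uniformly at random. Each pair undergoes a uniformly random two-qudit Clifford gate with probability $g$, and is left idle otherwise.
\item Each qudit is measured in the computational basis with probability $p$.
\end{enumerate}
All these choices are independent. We write $S_{N,T}\in\{0,\dots,N\}$ for the von Neumann entropy, in base $q$, of the state after $T$ steps, given the circuit and the measurement outcomes. It does not depend on these outcomes, and it is non-increasing in $T$. The stabilizer formalism, recalled in Appendix~\ref{app.background}, describes the circuit by linear algebra: a qudit corresponds to the symplectic plane $V=\F_q^2$, and a gate to an element of the symplectic group $\Sp(V^2)$.

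Our formula for the entropy involves random subspaces of $V$. For $\alpha=(\alpha(0),\alpha(1))\in\R^2$, write $\abs\alpha=\alpha(0)+\alpha(1)$, and let
\begin{equation}
\PP=\big\{\alpha\in\Rp^2\mid\abs\alpha\le1\big\}.
\end{equation}
We identify $\alpha\in\PP$ with a probability measure on $\{0,1,2\}$ by setting $\alpha(2)=1-\abs\alpha$. The Dirac masses are thus $\delta_0=(1,0)$, $\delta_1=(0,1)$ and $\delta_2=(0,0)$. A random subspace of $V$ is said to have law $\alpha$ if its dimension has law $\alpha$ and it is uniform given its dimension. If $U$ and $U'$ are independent with laws $\alpha$ and $\beta$, then
\begin{equation}\label{e.kernel}
\E\codim(U+U')=\ip\alpha\beta:=\alpha\cdot G\beta,\qquad\text{where}\qquad G=\begin{pmatrix}2&1\\1&\kappa\end{pmatrix},\qquad\kappa=\frac1{q+1}.
\end{equation}
Let $A$ be uniform on $\Sp(V^2)$ with probability $g$, and the identity otherwise. When three legs of this gate are confined to subspaces $U_1,U_2,U_3\subset V$, the fourth is confined to
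\begin{equation}\label{e.out}
\out(U_1,U_2,U_3)=\big\{v_4\in V\mid(v_3,v_4)\in A(U_1\oplus U_2)\text{ for some }v_3\in U_3\big\}.
\end{equation}
Taking $U_1,U_2$ of law $\alpha$ and $U_3,U_4$ of law $\beta$, independent of each other and of $A$, we define
\begin{equation}
\rho(\alpha,\beta)=\E\codim\big(A(U_1\oplus U_2)+U_3\oplus U_4\big),\qquad\Gamma(\alpha,\beta)=\text{law of }\dim\out(U_1,U_2,U_3).
\end{equation}
Both are polynomial in $(\alpha,\beta)$. For $b\in\{0,2\}$ and $m=(m_j^+,m_j^-)_{1\le j\le T}\in\PP^{2T}$, we use the boundary values $m_0^+=\delta_0$ and $m_{T+1}^-=\delta_b$, and set
\begin{equation}\label{e.psi}
\psi_b(m)=\frac12\sum_{j=0}^T\rho(m_j^+,m_{j+1}^-),\qquad\Theta_b(m)_j^\pm=\Gamma(m_{j\mp1}^\pm,m_j^\mp).
\end{equation}

We can now explain the strategy. The entropy is a difference of ranks of two sparse linear systems, indexed by $b\in\{0,2\}$. We enrich these systems by keeping only a fraction $t_j$ of the wires at step $j$, and by imposing random constraints on the loose ends, with intensities given by a non-negative measure $m$. The parameters range over
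\begin{equation}
\D=\big\{x=(t,m)\in\Rp^T\times\PP^{2T}\mid t_j+\abs{m_j^\pm}\le1\text{ for all }j\text{ and both signs}\big\}.
\end{equation}
The effect of adding a wire can be read off from the effect of adding constraints. This leads to the Hamilton-Jacobi equation, with one time variable for each step,
\begin{equation}\label{e.HJ}
\left\{
\begin{aligned}
\partial_{t_j}f&=\C_j(\nabla_mf)&&\text{on }\D,\quad1\le j\le T,\\
f(0,\cdot)&=\psi_b&&\text{on }\PP^{2T}.
\end{aligned}
\right.
\end{equation}
The non-linearities are defined on vectors of the form $\G\nu$ with $\nu\in\PP^{2T}$, where
\begin{equation}
(\G\nu)_j^\pm=G\nu_j^\mp\qquad\text{and}\qquad\C_j(\G\nu)=\ip{\nu_j^+}{\nu_j^-}.
\end{equation}
The matrix $\G$ is invertible and has non-negative entries, and $\sum_j\C_j(\G\nu)=\frac12\G\nu\cdot\nu$. This is the type of non-linearity studied in \cite{DM}. The main idea we take from that paper, where it is developed from \cite{CX}, is that such an equation needs no boundary condition, because its backward characteristics stay in the domain. This matters here since the circuit itself is a boundary point. Indeed, if a qudit escapes measurement at step $j$ with probability $w_j$, then the relevant parameter is
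\begin{equation}
x(w)=(t,m)\qquad\text{with}\qquad t_j=w_j,\qquad m_j^\pm=(1-w_j)\delta_1.
\end{equation}

The theorems of \cite{DM} do not apply directly. Our domain is bounded, and more seriously, $\G$ is indefinite, so their Hopf-Lax formula is unavailable. We will show that the formula is restored if the supremum is taken over fixed points only. Writing $(m+t\nu)_j^\pm=m_j^\pm+t_j\nu_j^\pm$, we define for $x=(t,m)\in\D$
\begin{gather}
\Phi_b(x,\nu)=\psi_b(m+t\nu)-\sum_{j=1}^Tt_j\ip{\nu_j^+}{\nu_j^-},\qquad\Fix_b(x)=\big\{\nu\in\PP^{2T}\mid\nu=\Theta_b(m+t\nu)\big\},\\
f_b(x)=\max_{\nu\in\Fix_b(x)}\Phi_b(x,\nu).\label{e.fb}
\end{gather}
The set $\Fix_b(x)$ is compact, and it is non-empty by Brouwer's theorem.

\begin{theorem}\label{t.formula}
Fix $T\ge1$ and $w\in[0,1]^T$, and suppose that the measurement probability at step $j$ is $1-w_j$. As $N$ tends to infinity, $S_{N,T}/N$ converges in $L^1$ to
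\begin{equation}\label{e.formula}
s(w)=f_0(x(w))-f_2(x(w))-1.
\end{equation}
\end{theorem}

We denote this limit by $s_T$ when $w_j=1-p$ for all $j$. Our main result describes its behavior in terms of the constants
\begin{equation}\label{e.pc}
\lambda=\frac{(q-1)(2q-1)}{q^2+1}\qquad\text{and}\qquad p_c=\frac{g\lambda}{1+g\lambda}.
\end{equation}

\begin{theorem}\label{t.transition}
There are constants $c,C\in(0,\infty)$, depending only on $q$, such that the following holds for all $T\ge1$, with $\eps=1-p/p_c$.
\begin{enumerate}
\item If $p<p_c$, then $c\,\eps^{5/2}\le s_T\le C\big(\eps+(gT)^{-2}\big)^{5/2}$.
\item If $p=p_c$ and $gT\ge1$, then $c\,(gT)^{-5}\le s_T\le C(gT)^{-5}$.
\item If $p>p_c$, then $s_T\le\big(\frac{1-p}{1-p_c}\big)^{T-2}$.
\end{enumerate}
In particular, $\lim_{T\to\infty}s_T>0$ if and only if $p<p_c$.
\end{theorem}

For $q=2$ and $g=1$, this gives $p_c=3/8$. The unmeasured wires percolate up to $p=2/3$, so the critical point is not the geometric one.

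In the continuous-time circuit, each pair of qudits undergoes a uniformly random Clifford gate at rate $1/(N-1)$, and each qudit is measured at rate $r\ge0$. Let $S_N(\tau)$ be the entropy at time $\tau$. Because the constants in Theorem~\ref{t.transition} do not depend on $g$, we can treat this model as a limit of discrete ones.

\begin{theorem}\label{t.continuous}
For every $\tau>0$, the ratio $S_N(\tau)/N$ converges in $L^1$ to a constant $\bar s(\tau)$. With the constants of Theorem~\ref{t.transition} and $\eps=1-r/\lambda$,
\begin{align*}
c\,\eps^{5/2}\le\bar s(\tau)&\le C(\eps+\tau^{-2})^{5/2}&&\text{if }r<\lambda,\\
c\,\tau^{-5}\le\bar s(\tau)&\le C\tau^{-5}&&\text{if }r=\lambda\text{ and }\tau\ge1,\\
\bar s(\tau)&\le e^{-(r-\lambda)\tau}&&\text{if }r>\lambda.
\end{align*}
For qubits, the critical rate is $\lambda=3/5$.
\end{theorem}

In these results, $N$ tends to infinity before the depth does. The residual entropy is expected to survive for a time exponential in $N$ \cite{GH,NRSR}, and we do not prove this. Nor do we treat Haar-distributed gates, for which the entropy is not a rank.

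We next compare our results with earlier work; see \cite{FKNV} for a survey of monitored circuits. The closest reference is \cite{NRSR}. It analyzes the minimal cut of the all-to-all circuit, which models the limit of infinite local dimension, and the exponent $5/2$ first appeared there. Theorem~\ref{t.transition} shows that Clifford circuits share this exponent for every $q$, at a different critical point. The tree recursion in \cite{NRSR} concerns generic gates with postselected measurements. Transitions on genuine trees were also studied in \cite{FNS,LWV}, and for Clifford gates in \cite{FC}. Other analytical treatments use replicas or special families of gates \cite{BSS,LVFL,Vijay}. Rigorous results include the analysis of purification under global scrambling between measurements \cite{FHH}, and proofs of long-range measurement-induced entanglement in certain shallow two-dimensional circuits \cite{BGLS,MHM}. These do not locate a critical point.

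On the side of methods, formulas for the rank or the mutual information of sparse random systems with prescribed degrees were proved in \cite{CEGHR,CHLMPP}. They concern a single type of scalar variable, or assume a convexity condition, and they do not cover our layered systems. We borrow from \cite{CEGHR} the use of pinned variables to remove short linear relations, and from \cite{ASS} the cavity scheme. For the sparse stochastic block model, the equation of \cite{DM} gives a one-sided bound \cite{DMsbm}, and the limit free energy, if it exists, is a critical value of the Hopf-Lax functional \cite{DMcrit}. Our Proposition~\ref{p.cavity} is an analogue of the latter result. For dense inference problems, the missing bound comes from the convex selection principle of \cite{CMX}. We replace it with an argument based on Harris's inequality \cite{Harris}.

The paper is organized as follows. Section~\ref{s.model} constructs the enriched linear systems and relates them to the circuit. Section~\ref{s.convergence} shows that their normalized redundancies converge to a solution of \eqref{e.HJ}. Section~\ref{s.formula} identifies this solution with \eqref{e.fb} and proves Theorem~\ref{t.formula}. Theorems~\ref{t.transition} and~\ref{t.continuous} are proved in Sections~\ref{s.transition} and~\ref{s.continuous}. The comparison principle for \eqref{e.HJ} is deferred to Appendix~\ref{app.HJ}, and Appendix~\ref{app.background} collects what we need about stabilizer states.

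\section{Construction of the enriched model}\label{s.model}

In this section, we define a family of random linear systems and express the entropy in terms of them. Until the end of Section~\ref{s.formula}, the parameters $q,g,T,b$ are fixed, and constants may depend on them.

Consider layers $0,\dots,T$, each containing $N/2$ gates that are independent copies of $A$. Each gate carries an unknown $v\in V^2$. It has two input sockets, whose values are the components of $v$, and two output sockets, whose values are the components of $Av$. The input sockets of layer $0$ are required to vanish. The output sockets of layer $T$ are required to vanish if $b=0$, and are unconstrained if $b=2$. For $1\le j\le T$, the input sockets of layer $j$ have \emph{type} $(j,+)$, and the output sockets of layer $j-1$ have type $(j,-)$.

Let $k=(k_j,k_j^\pm)$ be a point of $N\D\cap\Z^{5T}$. For each $j$, we impose the following constraints, at distinct sockets chosen uniformly at random.
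\begin{itemize}
\item We add $k_j$ \emph{wires}. A wire is an equation $v'=\gamma v$ between the value $v$ of a socket of type $(j,-)$ and the value $v'$ of a socket of type $(j,+)$, where $\gamma$ is uniform on $\Sp(V)$.
\item We require $k_j^\pm(0)$ sockets of type $(j,\pm)$ to vanish.
\item We require each of $k_j^\pm(1)$ sockets of type $(j,\pm)$ to lie on a uniformly random line.
\end{itemize}
The matrices $\gamma$ and the lines are independent. These three kinds of constraints consist of two, two and one scalar equations respectively. We call the result the system $(N,k)$. Its \emph{redundancy} $R_N(k)$ is the number of its scalar equations minus their rank, and we set $F_N(k)=\E R_N(k)$.

Adding a constraint increases the redundancy by at most two, so
\begin{equation}\label{e.lip}
\abs{F_N(k)-F_N(k')}\le2\|k-k'\|_1.
\end{equation}
The locations of the constraints can be generated from a uniform ordering of the sockets of each type. Transposing two sockets, or changing one gate, line or matrix $\gamma$, alters a bounded number of equations. The martingale obtained by revealing these data one at a time therefore has bounded increments, and
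\begin{equation}\label{e.var}
\Var R_N(k)\le CN.
\end{equation}

\begin{lemma}\label{l.circuit}
Condition the circuit on the number $k_j$ of unmeasured qudits at each step $j$, and let $k_j^\pm=(0,N-k_j)$. Then $S_{N,T}$ has the same law as $R^{(0)}-R^{(2)}-N$, where $R^{(0)}$ and $R^{(2)}$ are the redundancies of the systems $(N,k)$ for $b=0$ and $b=2$, built from the same randomness.
\end{lemma}

\begin{proof}
By Appendix~\ref{app.background}, we have $S_{N,T}=N-\dim\St$, where $\St$ is the image of $\{0\}$ under the composition of the linear relations that represent the operations. Appending a final layer of gates does not change $\dim\St$.

Inserting single-qudit maps in $\Sp(V)$, independently of the gates, does not change the law of $\dim\St$. To see this, follow a qudit between two consecutive non-idle gates, or between such a gate and an end of the circuit, or between the two ends if it meets no such gate. The relation along this stretch is the graph of an element of $\Sp(V)$ if it contains no measurement, and is a product of two lines otherwise. In both cases, the insertions amount to applying elements of $\Sp(V)$ at the two ends of the stretch. These are absorbed by the uniform gates, and they have no effect at the ends of the circuit.

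We may thus assume that each unmeasured qudit is acted on by a uniform $\gamma$, and that each measurement is a product of two independent uniform lines. Since the pairings are uniform and independent, the circuit is then the system $(N,k)$ with $b=2$, and $\St$ is the projection of its solution space onto the outputs of layer $T$. The kernel of this projection is the solution space for $b=0$. The latter system has $2N$ more equations, so $R^{(0)}-R^{(2)}=2N-\dim\St$.
\end{proof}

A socket of type $(j,\pm)$ that carries no constraint is called \emph{free}. Its \emph{message} is the subspace of values that it takes on the solutions of the system. A family of free sockets is \emph{decoupled} if the projection of the solution space onto these sockets is the product of their messages.

\begin{lemma}\label{l.increments}
The redundancy has the following increments.
\begin{enumerate}
\item Confining a free socket with message $U$ to a subspace $U'$ increases it by $\codim(U+U')$.
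\item Joining two decoupled sockets with messages $U,U'$ by a wire increases it by $\codim(\gamma U+U')$.
\item Add a new gate, and wire some of its sockets to a decoupled family of free sockets. For a wired socket $i$, let $U_i$ be the image of the message across the wire. Confine each other socket $i$ to a subspace $U_i$, possibly $V$. Then the redundancy increases by $\codim(A(U_1\oplus U_2)+U_3\oplus U_4)$. If the fourth socket is free, its message is $\out(U_1,U_2,U_3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case, we add $2-\dim U'$ equations and the rank grows by $\dim(U+U')-\dim U'$. In the second, we add two equations and the rank grows by $\dim(\gamma U+U')$. In the third, let $W=A(U_1\oplus U_2)$ and $W'=U_3\oplus U_4$. The dimension of the solution space changes by $\dim(W\cap W')-\sum_{i\text{ wired}}\dim U_i$. There are four new unknowns, two new equations for each wired socket, and $\codim U_i$ for each other socket. The redundancy therefore changes by
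\[
\dim(W\cap W')-4+\sum_{i=1}^4\codim U_i=4-\dim(W+W').
\]
The last assertion follows from decoupling and \eqref{e.out}.
\end{proof}

For $\alpha,\beta\in\R^2$, write $\alpha\preceq\beta$ if $\alpha(0)\le\beta(0)$ and $\abs\alpha\le\abs\beta$, and extend this order componentwise to $\PP^{2T}$. On $\PP$, it means that a subspace of law $\beta$ can be coupled to lie inside one of law $\alpha$. In particular, $\Gamma$ and $\Theta_b$ are non-decreasing for $\preceq$. The identity
\begin{equation}\label{e.positive}
\ip\alpha\beta=\kappa\big(\alpha(0)\beta(0)+\abs\alpha\abs\beta\big)+(1-\kappa)\big(\alpha(0)\abs\beta+\abs\alpha\beta(0)\big)
\end{equation}
shows that $\ip\alpha\beta\ge0$ whenever $\alpha,\beta\succeq0$. We keep the symbol $\le$ for the coordinatewise order.

When there are free sockets of every type, let $\nu_N(k)_j^\pm\in\PP$ be the law of the dimension of the message at a uniformly chosen free socket of type $(j,\mp)$. If $e$ is a coordinate direction of the variable $m$, then Lemma~\ref{l.increments} gives
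\begin{equation}\label{e.derivative}
F_N(k+e)-F_N(k)=\G\nu_N(k)\cdot e.
\end{equation}
If $k\le k'$, then the system $(N,k')$ is obtained from $(N,k)$ by adding constraints at uniformly chosen free sockets. This can only shrink the remaining messages, so
\begin{equation}\label{e.monotone}
k\le k'\quad\Longrightarrow\quad\nu_N(k)\preceq\nu_N(k').
\end{equation}
By \eqref{e.positive}--\eqref{e.monotone}, the function $F_N$ is convex along each such direction $e$.

\section{Convergence to the solution of the equation}\label{s.convergence}

In this section, we show that $F_N/N$ converges. Let $\D^\circ$ be the set of $(t,m)\in\D$ such that all coordinates of $m$ are positive and $t_j+\abs{m_j^\pm}<1$ for all $j$ and both signs. The times $t_j$ may vanish on $\D^\circ$. We use two notions of solution. Neither prescribes a boundary condition on $\D\setminus\D^\circ$.

\begin{definition}\label{d.sub}
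A continuous function $u:\D\to\R$ is a viscosity subsolution if the following holds. Whenever $\phi$ is continuously differentiable near $(t,m)\in\D^\circ$ and $u-\phi$ has a local maximum there relative to $\D$, there is $\nu\in\PP^{2T}$ such that, at this point,
\[
\nabla_m\phi=\G\nu\qquad\text{and}\qquad\partial_{t_j}\phi\le\ip{\nu_j^+}{\nu_j^-}\quad\text{for every }j\text{ with }t_j>0.
\]
\end{definition}

\begin{definition}\label{d.monotone}
A Lipschitz function $f:\D\to\R$ is a monotone solution if, on a subset of full measure, it is differentiable with
\begin{equation}\label{e.ae}
\nabla_mf(x)=\G\nu(x)\qquad\text{and}\qquad\partial_{t_j}f(x)=\ip{\nu_j^+(x)}{\nu_j^-(x)}\quad(1\le j\le T),
\end{equation}
where $\nu(x)\in\PP^{2T}$ and $\nu(x)\preceq\nu(x')$ whenever $x\le x'$.
\end{definition}

By \eqref{e.lip} and the Arzel\`a-Ascoli theorem, every sequence of even integers has a subsequence along which, for some Lipschitz function $f$ on $\D$,
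\begin{equation}\label{e.limit}
F_N(k_N)/N\to f(x)\qquad\text{whenever }k_N/N\to x.
\end{equation}
Such a limit is convex in each coordinate of $m$. At $t=0$ the gates are isolated, and the constraints on the sockets of a given gate are asymptotically independent. Hence $f(0,\cdot)=\psi_b$ by Lemma~\ref{l.increments}. We call $x\in\D^\circ$ \emph{regular} if $f$ has partial derivatives at $x$ in all coordinates of $m$. By Rademacher's theorem, almost every point is regular.

\begin{lemma}\label{l.regular}
Let $x$ be regular. There is $\nu=\nu(x)\in\PP^{2T}$ such that the following holds along the subsequence, whenever $k_N/N\to x$.
\begin{enumerate}
\item We have $\nu_N(k_N)\to\nu$.
\item Choose a fixed number of distinct free sockets of prescribed types, uniformly at random. With probability tending to one, they are decoupled. The dimensions of their messages are asymptotically independent, with law $\nu_j^\pm$ for a socket of type $(j,\mp)$.
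\end{enumerate}
Moreover, $f$ is differentiable at $x$ relative to $\D$, and \eqref{e.ae} holds at $x$.
\end{lemma}

\begin{proof}
We first identify the law of one message, then the joint law of several, and finally the time derivatives.

\step{1: one message.} Let $e$ be a coordinate direction of $m$, and let $n=\lfloor hN\rfloor$ for a small $h>0$. By convexity,
\[
\frac{F_N(k_N)-F_N(k_N-ne)}n\le\G\nu_N(k_N)\cdot e\le\frac{F_N(k_N+ne)-F_N(k_N)}n.
\]
Letting $N\to\infty$ and then $h\to0$ gives $\G\nu_N(k_N)\to\nabla_mf(x)$. Since $\det G=2\kappa-1\ne0$, the first claim follows, with $\G\nu=\nabla_mf(x)$.

\step{2: decoupling.} Let $U_i$ be the message at the $i$th chosen socket. Let $U_i'\subset U_i$ be its message when the other chosen sockets are required to vanish. The law of $\dim U_i'$ is a component of $\nu_N(k_N')$, where $k_N'-k_N$ is bounded. By Step 1, $\dim U_i$ and $\dim U_i'$ have the same limit law, so $U_i'=U_i$ with probability tending to one. The projection of the solution space lies between $\prod_iU_i'$ and $\prod_iU_i$, so the sockets are then decoupled.

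\step{3: independence.} Let $\hat\nu_N$ be the family of empirical laws of the message dimensions, indexed so that $\E\hat\nu_N=\nu_N(k_N)$. It suffices to prove that $\hat\nu_N\to\nu$ in $L^1$. Add $n$ random constraints in the direction $e$. Each of them increases the redundancy at least as much as it would if it were added alone. Hence
\[
\G\hat\nu_N\cdot e\le\frac1n\E\big[R_N(k_N+ne)-R_N(k_N)\mid\text{the system }(N,k_N)\big].
\]
By \eqref{e.var}, the right side converges in $L^1$ to $(f(x+he)-f(x))/h$. Letting $h\to0$, we see that the positive part of $\G(\hat\nu_N-\nu)\cdot e$ tends to zero in $L^1$. Its mean also tends to zero, so $\G\hat\nu_N\to\G\nu$ in $L^1$, as needed.

\step{4: time derivatives.} By the previous steps and Lemma~\ref{l.increments}, the increment of $F_N$ at $k_N$ in the direction $t_j$ converges to $\ip{\nu_j^+}{\nu_j^-}$. All increments therefore converge, for every sequence with $k_N/N\to x$. Equivalently, they are uniformly close to their limits when $N$ is large and $k/N$ is close to $x$. Summing them along lattice paths shows that $f$ is differentiable at $x$ and satisfies \eqref{e.ae}.
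\end{proof}

\begin{proposition}\label{p.convergence}
The convergence \eqref{e.limit} holds along all even integers, and the limit $f$ is a monotone solution with $f(0,\cdot)=\psi_b$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l.regular} and \eqref{e.monotone}, every subsequential limit $f$ is a monotone solution. It is also a viscosity subsolution. Indeed, suppose that $f-\phi$ has a local maximum at $x\in\D^\circ$. Along each coordinate of $m$, the convex function $f$ is touched from above by a differentiable function, so $x$ is regular. Then \eqref{e.ae} holds at $x$, and the derivatives of $f$ and $\phi$ agree in $m$ and in each positive $t_j$. The comparison principle, Proposition~\ref{p.comparison}, now shows that any two subsequential limits are equal.
\end{proof}

\section{Hopf-Lax formula over fixed points}\label{s.formula}

In this section, we prove that the limit $f$ in Proposition~\ref{p.convergence} is $f_b$. We first compute the derivatives of $\Phi_b$. For $W=A(U_1\oplus U_2)$, we have
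\[
\codim(W+U_3\oplus U_4)=\codim(W+U_3\oplus V)+\codim\big(\out(U_1,U_2,U_3)+U_4\big).
\]
The law of $A$ is invariant under inversion and under conjugation by the exchange of the two qudits. It follows that $\rho$ is symmetric and that $\nabla_\beta\rho(\alpha,\beta)=2G\,\Gamma(\alpha,\beta)$. Thus $\nabla\psi_b=\G\Theta_b$, and the derivative of $\Phi_b(x,\cdot)$ at $\nu$ in a direction $\dot\nu$ is
\begin{equation}\label{e.dPhi}
\sum_{j,\pm}t_j\ip{\dot\nu_j^\pm}{\Theta_b(m+t\nu)_j^\mp-\nu_j^\mp}.
\end{equation}
In particular, for $\nu\in\Fix_b(x)$,
\begin{equation}\label{e.critical}
\nabla_\nu\Phi_b(x,\nu)=0,\qquad\nabla_m\Phi_b(x,\nu)=\G\nu,\qquad\partial_{t_j}\Phi_b(x,\nu)=\ip{\nu_j^+}{\nu_j^-}.
\end{equation}

The next lemma rests on the monotonicity of a potential along a monotone iteration, a device familiar from coding theory \cite{KYMP}.

\begin{lemma}\label{l.iteration}
Let $x,x'\in\D$ satisfy $x\le x'$ or $x'\le x$. For every $\nu\in\Fix_b(x)$, we have $f_b(x')\ge\Phi_b(x',\nu)$.
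\end{lemma}

\begin{proof}
Suppose that $x\le x'=(t',m')$. Set $\nu^0=\nu$ and $\nu^{n+1}=\Theta_b(m'+t'\nu^n)$. Since $\Theta_b$ is non-decreasing, we have $\nu^0\preceq\nu^1$, and the sequence increases to a point $\nu^\infty\in\Fix_b(x')$. Any $\tilde\nu$ on the segment from $\nu^n$ to $\nu^{n+1}$ satisfies $\Theta_b(m'+t'\tilde\nu)\succeq\nu^{n+1}\succeq\tilde\nu$. By \eqref{e.dPhi} and \eqref{e.positive}, the function $\Phi_b(x',\cdot)$ is non-decreasing along this segment. Hence $\Phi_b(x',\nu)\le\Phi_b(x',\nu^\infty)\le f_b(x')$. If $x'\le x$, then the sequence decreases. Both arguments of each bracket in \eqref{e.dPhi} change sign, and the conclusion is the same.
\end{proof}

\begin{proposition}\label{p.lower}
The function $f_b$ is Lipschitz continuous, and $f_b\le f$.
\end{proposition}

\begin{proof}
Since $\Phi_b$ is a polynomial, Lemma~\ref{l.iteration} gives a Lipschitz bound between comparable points. Any two points of $\D$ are comparable to their coordinatewise minimum, which lies in $\D$. So $f_b$ is Lipschitz continuous.

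Suppose that $f_b-\phi$ has a local maximum at $x\in\D^\circ$, and let $\nu$ attain the maximum in \eqref{e.fb}. By Lemma~\ref{l.iteration}, the function $\Phi_b(\cdot,\nu)-\phi$ has a local maximum at $x$ along each coordinate line. Together with \eqref{e.critical}, this shows that $f_b$ is a viscosity subsolution. As $f_b(0,\cdot)=\psi_b$, Proposition~\ref{p.comparison} gives $f_b\le f$.
\end{proof}

\begin{proposition}\label{p.cavity}
If $x$ is regular, then $\nu(x)\in\Fix_b(x)$ and $f(x)=\Phi_b(x,\nu(x))$.
\end{proposition}

\begin{proof}
Write $x=(t,m)$ and $\nu=\nu(x)$, and let $k_N=\lfloor Nx\rfloor$ coordinatewise. In the system $(N+2,k_{N+2})$, delete one uniformly chosen gate from each layer, together with the constraints that involve it. Let $\Delta\in\Z^{5T}$ count the deleted constraints of each kind. This vector is bounded. Two sockets of each type are deleted, so $\E\Delta\to(4t,2m)$.

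With probability tending to one, no wire joins two deleted gates. Condition on this event and on the kind of constraint carried by each deleted socket. What remains is then distributed as the system $(N,k_{N+2}-\Delta)$, and the sockets that have lost a wire are uniformly chosen among its free sockets. Lemma~\ref{l.regular} applies to them.

Now restore the deleted gates. The kinds of constraints on their sockets are asymptotically independent, and the random matrices on the wires make the incoming lines uniform and independent. The subspaces $U_i$ in Lemma~\ref{l.increments} are therefore asymptotically independent, with law $m_j^\pm+t_j\nu_j^\pm$ at a socket of type $(j,\pm)$. By decoupling, restoring one gate does not affect the sockets to which the others are attached.

This has two consequences. First, the messages at the free sockets of the restored gates have limit laws $\Theta_b(m+t\nu)$. They also have limit laws $\nu$, by Lemma~\ref{l.regular} for the system $(N+2,k_{N+2})$. Thus $\nu\in\Fix_b(x)$. Second,
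\[
F_{N+2}(k_{N+2})=\E F_N(k_{N+2}-\Delta)+2\psi_b(m+t\nu)+o(1).
\]
The increments of $F_N$ near $k_N$ converge to the derivatives of $f$ at $x$, so
\[
F_{N+2}(k_{N+2})-F_N(k_N)=\nabla f(x)\cdot\big(k_{N+2}-k_N-(4t,2m)\big)+2\psi_b(m+t\nu)+o(1).
\]
Summing over even $N$ and normalizing gives $f(x)=\psi_b(m+t\nu)-\sum_jt_j\partial_{t_j}f(x)$. By \eqref{e.ae}, this is $\Phi_b(x,\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.formula}]
Propositions~\ref{p.lower} and~\ref{p.cavity} give $f=f_b$ at regular points, and hence on $\D$ by continuity. The random vector $k$ in Lemma~\ref{l.circuit} satisfies $k/N\to x(w)$ in $L^1$. By \eqref{e.lip}, \eqref{e.var} and Proposition~\ref{p.convergence}, it follows that $R^{(b)}/N\to f_b(x(w))$ in $L^1$ for both values of $b$. Lemma~\ref{l.circuit} then gives \eqref{e.formula}.
\end{proof}

\section{The phase transition}\label{s.transition}

In this section, we deduce Theorem~\ref{t.transition} from \eqref{e.formula}. We differentiate the formula in $w$, and bound the derivative uniformly over fixed points. From here on, $c$, $C$ and the constants implied by $O(\cdot)$ depend only on $q$. For $\alpha\in\PP$, set
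\[
z(\alpha)=\alpha(0)+\alpha(2)\qquad\text{and}\qquad\sigma(\alpha)=\alpha(0)-\alpha(2).
\]
We use the constants
\[
\theta=\frac{(q-1)^2}{q^2+1},\qquad B=\frac{q(q-1)}{q^2+1},\qquad\theta'=\frac{(q-1)(q-2)}{q^2+1},\qquad\Lambda=1+g\lambda,\qquad\pi=\frac{gB}\Lambda.
\]
They satisfy $\lambda=\theta+B=3\theta-\theta'$, $0\le\theta'<\theta$, $\Lambda=1/(1-p_c)\le3$ and $cg\le\pi\le\min(g,1/2)$. Finally, let
\begin{equation}\label{e.chi}
\chi(a,a')=a+g\big(\theta a+Ba'-\theta(a^2+2aa')+\theta'a^2a'\big).
\end{equation}
Since $\Lambda(1-\pi)=1+g\theta$, we have on $[0,1]^2$ that
\begin{equation}\label{e.chi.bound}
\chi(a,a')\le\Lambda\big((1-\pi)a+\pi a'\big)-g\theta a^2.
\end{equation}

\begin{lemma}\label{l.gate}
The function $\chi$ maps $[0,1]^2$ to $[0,1]$ and is non-decreasing in each variable. For all $\alpha,\beta\in\PP$,
\begin{equation}\label{e.domination}
z(\Gamma(\alpha,\beta))\le\chi(z(\alpha),z(\beta)).
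\end{equation}
If $\alpha(2)=\beta(2)=0$, then equality holds and $\Gamma(\alpha,\beta)(2)=0$. Moreover, for $\varphi\in\{z,\sigma\}$,
\begin{equation}\label{e.linear}
\varphi(\Gamma(\alpha,\beta))=\Lambda\big((1-\pi)\varphi(\alpha)+\pi\varphi(\beta)\big)+O\big(g\max(z(\alpha),z(\beta))^2\big).
\end{equation}
\end{lemma}

\begin{proof}
For an idle gate, $\out(U_1,U_2,U_3)=U_2$. Consider now a uniform gate, and suppose first that each $U_i$ is zero or a line. Then $U_i\subset U_i^\perp$, so Lemma~\ref{l.duality} shows that the output is contained in its own orthogonal. It is thus zero or a line, and it is a line if all three $U_i$ are lines. The probability that it is zero is as follows.
\[
\begin{array}{l|cc}
&U_3\text{ a line}&U_3=0\\\hline
U_1\text{ and }U_2\text{ lines}&0&1-\frac{q+1}{q^2+1}\\[3pt]
\text{exactly one of }U_1,U_2\text{ zero}&1-\frac q{q^2+1}&1-\frac1{q^2+1}\\[3pt]
U_1=U_2=0&1&1
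\end{array}
\]
In the first row, $A(U_1\oplus U_2)$ is uniform among the $(q+1)(q^2+1)$ Lagrangian planes. It meets $0\oplus V$ non-trivially exactly when it is one of the $(q+1)^2$ products of two lines. In the second row, it is spanned by a uniform non-zero vector $(v_3,v_4)$, and the output is non-zero exactly when $v_3\in U_3$ and $v_4\ne0$. Averaging the table, and mixing with the idle gate, gives \eqref{e.chi}. This proves the case of equality. It also gives the range and the monotonicity of $\chi$.

For general $U_i$, replace those that are not lines by zero, and call the resulting output $U^0$. Replacing them by $V$ instead gives $(U^0)^\perp$, by Lemma~\ref{l.duality}. The actual output lies between these two subspaces, so it is a line whenever $U^0$ is one. This proves \eqref{e.domination}.

Suppose finally that exactly one $U_i$ is not a line. By the table and duality, the output equals this $U_i$ with probability $(1+\theta)/2$ if $i\le2$, and with probability $B$ if $i=3$. Otherwise it is a line. The probability that two or more $U_i$ are not lines is $O(\max(z(\alpha),z(\beta))^2)$, and idle gates contribute no error. This gives \eqref{e.linear}.
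\end{proof}

Given $w\in[0,1]^T$ and $\nu\in\Fix_b(x(w))$, we write $z_j^\pm=z(\nu_j^\pm)$ and $\sigma_j^\pm=\sigma(\nu_j^\pm)$. The fixed point equation reads
\begin{equation}\label{e.fixed}
\nu_j^\pm=\Gamma(\mu_{j\mp1}^\pm,\mu_j^\mp),\qquad\text{where}\qquad\mu_j^\pm=(1-w_j)\delta_1+w_j\nu_j^\pm,
\end{equation}
with $\mu_0^+=\delta_0$ and $\mu_{T+1}^-=\delta_b$. These boundary values force $\nu_1^+=\delta_0$ and $\nu_T^-=\delta_b$. Note that $z(\mu_j^\pm)=w_jz_j^\pm$ and $\sigma(\mu_j^\pm)=w_j\sigma_j^\pm$. We also set
\begin{equation}\label{e.Q}
Q_j(\nu)=\ip{\nu_j^+-\delta_1}{\nu_j^--\delta_1}=\tfrac12\sigma_j^+\sigma_j^--\big(\tfrac12-\kappa\big)z_j^+z_j^-,
\end{equation}
where the second equality follows from \eqref{e.positive}. Since $\abs{\sigma_j^\pm}\le z_j^\pm$ and $\kappa<1/2$,
\begin{equation}\label{e.Q.bounds}
-(1-\kappa)z_j^+z_j^-\le Q_j(\nu)\le\kappa\sigma_j^+\sigma_j^-\le\kappa z_j^+z_j^-.
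\end{equation}

\begin{lemma}\label{l.envelope}
Let $a\mapsto w(a)\in[0,1]^T$ be a rational function on a compact interval. For all but finitely many $a$, there is $\nu\in\Fix_b(x(w(a)))$ such that
\begin{equation}\label{e.envelope}
\frac{\mathrm d}{\mathrm da}f_b(x(w(a)))=\sum_{j=1}^Tw_j'(a)\big(Q_j(\nu)-\kappa\big).
\end{equation}
The same expression gives the derivative of $\Phi_b(x(w(a)),\nu(a))$ along any differentiable family of fixed points $\nu(a)$.
\end{lemma}

\begin{proof}
At a fixed point, \eqref{e.critical} shows that the derivative of $\Phi_b(x(w),\nu)$ in $\nu$ vanishes, and that its derivative in $w_j$ is $\ip{\nu_j^+}{\nu_j^-}-\ip{\delta_1}{\nu_j^++\nu_j^-}=Q_j(\nu)-\kappa$. This proves the second claim. The set of pairs $(a,\nu)$ such that $\nu$ attains the maximum defining $f_b(x(w(a)))$ is semi-algebraic. It therefore admits a semi-algebraic selection $\nu(a)$, which is differentiable outside a finite set \cite[Chapters 6 and 7]{vdD}. The first claim follows from the second.
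\end{proof}

\subsection{Lower bounds}

For $a\in[0,1]$, define
\[
\omega(a)=\frac1{1+g(\lambda-3\theta a+\theta'a^2)},\qquad\text{so that}\qquad\omega(a)\chi(a,a)=a.
\]
We have $\omega(0)=1-p_c$, $\omega(1)=1$, $a\le\omega(a)$ and $cg\le\omega'\le Cg$. By Lemma~\ref{l.stability}, lowering $w_1$ and $w_T$ cannot increase $s(w)$. We use this freedom to make the fixed points small up to the two ends of the circuit.

\begin{lemma}\label{l.profile}
Let $T\ge3$ and $a\in[0,1]$. Suppose that $w_1=w_T=a$ and that $w_j\in[\omega(0),\omega(a)]$ for $1<j<T$. Every $\nu\in\Fix_b(x(w))$ satisfies $z(\mu_j^\pm)\le a$ for $1\le j\le T$. If $a>0$ and $\varphi\in\{z,\sigma\}$, then the numbers
\[
r_j^\pm=\varphi(\mu_j^\pm)/a\in[-1,1]\qquad\text{and}\qquad d_j=r_j^+-r_{j+1}^-
\]
satisfy, for $1<j<T$,
\begin{equation}\label{e.transport}
d_j-d_{j-1}=O(ga)\qquad\text{and}\qquad r_j^+-r_{j-1}^+=-\pi d_{j-1}+O(ga).
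\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be the largest of the $z(\mu_j^\pm)$ with $1\le j\le T$. If $M>a$, then it is attained at some $1<j<T$, and \eqref{e.domination} gives the contradiction
\[
M\le\omega(a)\chi(M,M)=M\omega(a)/\omega(M)<M.
\]
Next, for $1<j<T$ we have $w_j\Lambda=1+O(ga)$. By \eqref{e.linear} and \eqref{e.fixed},
\[
r_j^+=(1-\pi)r_{j-1}^++\pi r_j^-+O(ga),\qquad r_j^-=(1-\pi)r_{j+1}^-+\pi r_j^++O(ga).
\]
The first of these is the second relation in \eqref{e.transport}. They also show that $r_j^+-r_j^-$ equals both $(1-\pi)d_{j-1}$ and $(1-\pi)d_j$ up to $O(ga)$, which gives the first relation.
\end{proof}

\begin{proposition}\label{p.mixed}
If $p<p_c$, then $s_T\ge c\,\eps^{5/2}$.
\end{proposition}

\begin{proof}
Since $s_T$ is non-increasing, we may take $T$ as large as we wish. Let $a_*$ solve $\omega(a_*)=1-p$. As $p_c-p=\eps p_c\ge cg\eps$, we have $a_*\ge c\eps$. Consider the path
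\[
w(a)=(a,\omega(a),\dots,\omega(a),a),\qquad0\le a\le a_*,
\]
and recall that $s_T\ge s(w(a_*))$. We first bound the derivative along this path by a sum of non-negative terms, and then show that many of these terms are large.

\step{1: an explicit fixed point.} Let $\bar z=\chi(a,a)\ge a$. Define $\nu^*(a)$ by setting its components $(1,+)$ and $(T,-)$ to $\delta_0$, and all others to $\bar z\delta_0+(1-\bar z)\delta_1$. The case of equality in Lemma~\ref{l.gate} shows that $\nu^*(a)\in\Fix_0(x(w(a)))$. Therefore
\[
H(a):=\Phi_0(x(w(a)),\nu^*(a))-f_2(x(w(a)))-1\le s(w(a)).
\]
At $a=0$, Lemma~\ref{l.profile} forces $\mu_j^\pm=\delta_1$ for $1\le j\le T$, so the fixed point is unique and $H(0)=s(w(0))\ge0$. The function $H$ is Lipschitz continuous. By Lemma~\ref{l.envelope}, for almost every $a$ there is $\nu\in\Fix_2(x(w(a)))$ with
\[
H'(a)=\sum_{j=1}^Tw_j'(a)\big(Q_j(\nu^*)-Q_j(\nu)\big).
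\]
By Lemma~\ref{l.profile} and \eqref{e.domination}, each $z_j^\pm$ is at most its counterpart for $\nu^*$. The upper bounds in \eqref{e.Q.bounds} are equalities for $\nu^*$, so every term of the sum is non-negative. Apply Lemma~\ref{l.profile} with $\varphi=\sigma$. For $1<j<T$ we have $\sigma_j^\pm=\bar zr_j^\pm$, and so $Q_j(\nu^*)-Q_j(\nu)\ge\kappa\bar z^2(1-r_j^+r_j^-)$. Hence
\begin{equation}\label{e.count}
H'(a)\ge cga^2\,\#\big\{1<j<T\mid\abs{r_j^+}\le1/2\big\}.
\end{equation}

\step{2: the sign changes slowly.} Let $\ell=\lceil1/(g\sqrt a)\rceil$, and suppose that $T\ge\ell+2$. Given $1\le j<T$, choose $i$ with $1\le i\le j\le i+\ell<T$. Summing \eqref{e.transport} gives
\[
r_{i+\ell}^+-r_i^+=-\pi\ell\big(d_j+O(ga\ell)\big)+O(ga\ell).
\]
The left side is at most two in absolute value, so $\abs{d_j}\le C\sqrt a$. By \eqref{e.transport}, the increments of $r^+$ are then at most $Cg\sqrt a$. Now $r_1^+=1$, and $r_T^-=-1$ because $b=2$. If $a$ is at most a small constant $a_0$, then $r_{T-1}^+=-1+d_{T-1}<-1/2$. The sequence $r^+$ thus crosses $[-1/2,1/2]$, and it spends at least $c/(g\sqrt a)$ steps there. By \eqref{e.count}, $H'(a)\ge ca^{3/2}$.

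Let $a_1=\min(a_0,a_*)\ge c\eps$. For $T$ large, this bound holds almost everywhere on $[a_1/2,a_1]$. Since $H$ is non-decreasing, we obtain $s_T\ge H(a_*)\ge ca_1^{5/2}$.
\end{proof}

\begin{proposition}\label{p.critical}
If $p=p_c$ and $gT\ge1$, then $s_T\ge c\,(gT)^{-5}$.
\end{proposition}

\begin{proof}
By monotonicity, we may assume that $T\ge3$. Let $a_1=c_0(gT)^{-2}$ for a small constant $c_0\le1/3$, and use the path $w(a)=(a,\omega(0),\dots,\omega(0),a)$ on $[0,a_1]$. For almost every $a$, there are fixed points $\nu$ for $b=0$ and $\nu'$ for $b=2$ such that
\[
\frac{\mathrm d}{\mathrm da}s(w(a))=Q_1(\nu)-Q_1(\nu')+Q_T(\nu)-Q_T(\nu').
\]
Apply Lemma~\ref{l.profile} to either fixed point, with $\varphi\in\{z,\sigma\}$. Summing \eqref{e.transport} gives
\[
d_1=\frac{r_1^+-r_T^-}{1+\pi(T-2)}+O(gTa).
\]
Here $r_1^+=1$. Also $r_T^-=1$, except for the fixed point $\nu'$ and $\varphi=\sigma$, where $r_T^-=-1$. By \eqref{e.linear}, the value of $\varphi$ on the component $(1,-)$ of the fixed point is $a\Lambda(1-(1-\pi)d_1)+O(ga^2)$. Its value on the component $(1,+)$ is one. Substituting in \eqref{e.Q}, we find
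\[
Q_1(\nu)-Q_1(\nu')=\frac{a\Lambda(1-\pi)}{1+\pi(T-2)}+O(gTa^2)\ge\frac{ca}{gT},
\]
provided that $c_0$ is small. The same bound holds at $j=T$, by reversing the order of the indices and changing the sign of $\sigma$ for $\nu'$. Integration gives $s_T\ge s(w(a_1))\ge ca_1^2/(gT)$.
\end{proof}

\subsection{Upper bounds}

For the upper bounds, we gradually measure all the qudits at a single step. Given $1\le i\le T$ and $u\in[0,1]$, let $w_i=u(1-p)$, and let $w_j=1-p$ for $j\ne i$. Call a vector $z\in[0,1]^{2T}$ \emph{$(i,u)$-admissible} if, with $\zeta_j^\pm=w_jz_j^\pm$,
\begin{equation}\label{e.admissible}
z_j^\pm\le\chi(\zeta_{j\mp1}^\pm,\zeta_j^\mp)\qquad\text{for }1<j<T.
\end{equation}
Every fixed point gives an admissible vector, by \eqref{e.domination}. When $u=0$, the state is pure after step $i$, so $s(w)=0$. Lemma~\ref{l.envelope} and \eqref{e.Q.bounds} therefore imply that
\begin{equation}\label{e.cut}
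s_T\le\int_0^1\sup\big\{z_i^+z_i^-\mid z\text{ is }(i,u)\text{-admissible}\big\}\,\mathrm du.
\end{equation}
We estimate the integrand by a discrete version of the test function method \cite{MP}.

\begin{lemma}\label{l.test}
Let $p\le p_c$, $\eta=\eps+(gT)^{-2}$ and $\ell=1/(8g\sqrt\eta)$. If $\eta$ is at most a small constant and $T/4\le i\le3T/4$, then every $(i,u)$-admissible vector satisfies
\begin{equation}\label{e.test}
(1-u)z_i^\pm+g\sum_{\abs{j-i}\le\ell/4}(\zeta_j^\pm)^2\le C\eta^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $h=(1-\pi)/(2\pi)\le C/g$. We have $\ell\le T/8$, and $\ell\ge8(h+1)$ when $\eta$ is small. Set
\[
P(y)=\big(1-(y-i)^2/\ell^2\big)_+,\qquad\phi=P^4,\qquad\phi_j^\pm=\phi(j\pm h).
\]
The weights $\phi_j^\pm$ vanish unless $1<j<T$. Since $(1-p)\Lambda=1+g\lambda\eps$, the bounds \eqref{e.admissible} and \eqref{e.chi.bound} give
\[
\frac{1-u}\Lambda z_j^\pm\mathbf 1_{\{j=i\}}+(1-g\lambda\eps)\zeta_j^\pm\le\frac{z_j^\pm}\Lambda\le(1-\pi)\zeta_{j\mp1}^\pm+\pi\zeta_j^\mp-\frac{g\theta}\Lambda(\zeta_{j\mp1}^\pm)^2.
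\]
Multiplying by $\phi_j^\pm$ and summing yields
\begin{equation}\label{e.summed}
\frac{1-u}\Lambda\sum_\pm\phi_i^\pm z_i^\pm+\frac{g\theta}\Lambda\sum_{j,\pm}\phi_{j\pm1}^\pm(\zeta_j^\pm)^2\le\sum_{j,\pm}K_j^\pm\zeta_j^\pm,
\end{equation}
where $K_j^\pm=(1-\pi)\phi_{j\pm1}^\pm+\pi\phi_j^\mp-\phi_j^\pm+g\lambda\eps\phi_j^\pm$.

Expand $\phi$ around $j\pm h$. The first-order terms in $K_j^\pm$ cancel because $1-\pi=2\pi h$. The second-order terms are bounded by $C(1+\pi h^2)\le C/g$ times the supremum of $\abs{\phi''}$ between $j\mp h$ and $j\pm(h+1)$. We have $\abs{\phi''}\le C\ell^{-2}P^2$ and $\phi\le P^2$. Since $P$ is $(2/\ell)$-Lipschitz, it satisfies $P^2\le2(\phi_{j\pm1}^\pm)^{1/2}+C\eta$ on this interval. Consequently,
\[
K_j^\pm\zeta_j^\pm\le Cg\eta\big((\phi_{j\pm1}^\pm)^{1/2}+\eta\big)\zeta_j^\pm\le\frac{g\theta}{2\Lambda}\phi_{j\pm1}^\pm(\zeta_j^\pm)^2+Cg\eta^2.
\]
Only $O(\ell)$ of the $K_j^\pm$ are non-zero. After absorbing the quadratic terms, we find that the left side of \eqref{e.summed} is at most $Cg\eta^2\ell\le C\eta^{3/2}$. This implies \eqref{e.test}, as $\phi\ge c$ within distance $3\ell/8$ of $i$.
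\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.transition}]
The lower bounds are Propositions~\ref{p.mixed} and~\ref{p.critical}. Let $i_0=\lceil T/2\rceil$.

Suppose that $p\le p_c$. Since $s_T\le1$, we may assume that $\eta$ in Lemma~\ref{l.test} is small. Let $\hat z$ be the coordinatewise supremum of all $(i_0,1)$-admissible vectors. Because $\chi$ is non-decreasing, $\hat z$ is itself $(i_0,1)$-admissible, and it dominates every $(i,u)$-admissible vector, for any $i$ and $u$. Applying \eqref{e.test} to $\hat z$, we find an index $i$ with $\abs{i-i_0}\le\ell/4$ and
\[
(\hat z_i^+)^2+(\hat z_i^-)^2\le\frac{C\eta^{3/2}}{g\ell}\le C\eta^2.
\]
We use this index in \eqref{e.cut}, and apply \eqref{e.test} again to get
\[
s_T\le C\int_0^1\min\Big(\eta,\frac{\eta^{3/2}}{1-u}\Big)^2\,\mathrm du\le C\eta^{5/2}.
\]

Suppose now that $p>p_c$. By \eqref{e.chi.bound}, admissible vectors satisfy $z_j^\pm\le(1-p)\Lambda\max(z_{j\mp1}^\pm,z_j^\mp)$ for $1<j<T$. By induction on $n$, we have $z_j^\pm\le((1-p)\Lambda)^n$ whenever $n<j\le T-n$. Taking $j=i=i_0$ and $n=i_0-1$ in \eqref{e.cut} gives the third assertion.
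\end{proof}

\section{The circuit in continuous time}\label{s.continuous}

In this section, we approximate the continuous-time circuit by discrete circuits with a small gate density.

\begin{proof}[Proof of Theorem~\ref{t.continuous}]
Fix a large $T$, and let $h=\tau/T$. Consider the discrete circuit with
\[
g=h\qquad\text{and}\qquad p=\frac{rh}{1+\lambda h},
\]
so that $gT=\tau$ and $p/p_c=r/\lambda$. We couple each of its steps with a time interval of length $h$, using independent sequences of uniform pairs and of uniform qudits. The continuous circuit uses initial segments of these sequences, of Poisson lengths with means $Nh/2$ and $Nrh$, in a random time order. The discrete circuit reads each sequence and skips every term that overlaps a term already accepted from it. It stops after accepting a binomial number of terms, with means $Nh/2$ and $Np$ respectively. A pair used by both circuits receives the same gate.

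Delete each operation that is used by only one circuit, or that shares a qudit with another operation of the same step in either circuit. The expected number of deletions in one step is at most $C_r(Nh^2+\sqrt N)$, where $C_r$ depends only on $r$ and $q$. The remaining operations are common to both circuits, and within a step they act on disjoint sets of qudits, so their order is irrelevant. By Lemma~\ref{l.stability} and Theorem~\ref{t.formula},
\[
\limsup_{N\to\infty}\E\Big\lvert\frac{S_N(\tau)}N-s_T\Big\rvert\le\frac{8C_r\tau^2}T.
\]
Hence these numbers $s_T$ form a Cauchy sequence, and $S_N(\tau)/N$ converges in $L^1$ to their limit $\bar s(\tau)$. The bounds follow by letting $T\to\infty$ in Theorem~\ref{t.transition}, since $(1-p)/(1-p_c)=1-(r-\lambda)h$.
\end{proof}

\appendix

\section{Comparison principle without boundary conditions}\label{app.HJ}

In this appendix, we compare the two notions of solution in Definitions~\ref{d.sub} and~\ref{d.monotone}. As in \cite{CX,DM}, a penalty that blows up at the boundary is harmless because the non-linearity is monotonic.

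\begin{proposition}\label{p.comparison}
Let $u$ be a viscosity subsolution and $f$ a monotone solution. If $u(0,\cdot)\le f(0,\cdot)$, then $u\le f$ on $\D$.
\end{proposition}

\begin{proof}
We first turn $f$ into a classical supersolution, and then use it as a test function for $u$.

\step{1: smoothing.} Extend $f$ to a Lipschitz function on $\R^{5T}$. Let $\xi$ be uniform on $[0,1]^{5T}$, and for a small $h>0$, set $f^h(x)=\E f(x+h\xi)$. This function is continuously differentiable, and $\abs{f^h-f}\le Lh$ for some constant $L$. Let $\D_h$ be the set of points of $\D^\circ$ at which $t_j+\abs{m_j^\pm}<1-3h$ for all $j$ and both signs. For $x\in\D_h$, we have $x+h\xi\in\D$, and we define $\bar\nu(x)=\E\nu(x+h\xi)\in\PP^{2T}$.

By \eqref{e.positive}, the quantity $\ip{\nu_j^+}{\nu_j^-}$ at $x+h\xi$ is a combination, with non-negative coefficients, of products of two bounded non-decreasing functions of $\xi$. These functions are defined almost everywhere, and they extend to non-decreasing functions on the cube by taking suprema over smaller points. Harris's inequality \cite{Harris} states that non-decreasing functions of independent random variables are non-negatively correlated. Hence, on $\D_h$,
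\begin{equation}\label{e.super}
\nabla_mf^h=\G\bar\nu\qquad\text{and}\qquad\partial_{t_j}f^h\ge\ip{\bar\nu_j^+}{\bar\nu_j^-}.
\end{equation}

\step{2: penalizing the boundary.} On $\D_h$, define
\[
\Pi(t,m)=\sum_{j,\pm}\bigg(\frac1{m_j^\pm(0)}+\frac1{m_j^\pm(1)}+\frac1{1-3h-t_j-\abs{m_j^\pm}}\bigg).
\]
Elements of $\PP$ have non-negative entries and mass at most one. Therefore
\begin{equation}\label{e.barrier}
\sum_\pm\alpha^\pm\cdot\nabla_{m_j^\pm}\Pi\le\partial_{t_j}\Pi\qquad\text{for all }\alpha^+,\alpha^-\in\PP.
\end{equation}
For $\eta>0$, the function $u-f^h-\eta(\Pi+\sum_jt_j)$ attains its maximum over $\D_h$ at some point $(t,m)$. Suppose that $t_j>0$ for some $j$. By Definition~\ref{d.sub} and \eqref{e.super}, there is $\nu\in\PP^{2T}$ such that, at this point,
\[
\G(\nu-\bar\nu)=\eta\nabla_m\Pi\qquad\text{and}\qquad\eta(\partial_{t_j}\Pi+1)\le\ip{\nu_j^+}{\nu_j^-}-\ip{\bar\nu_j^+}{\bar\nu_j^-}.
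\]
With $\alpha^\pm=(\nu_j^\pm+\bar\nu_j^\pm)/2\in\PP$, the last difference equals
\[
\sum_\pm\alpha^\pm\cdot G(\nu_j^\mp-\bar\nu_j^\mp)=\eta\sum_\pm\alpha^\pm\cdot\nabla_{m_j^\pm}\Pi.
\]
This contradicts \eqref{e.barrier}. Thus $t=0$, and the maximum is at most $Lh$. Letting $\eta\to0$ and then $h\to0$ gives $u\le f$ on $\D^\circ$, and on $\D$ by continuity.
\end{proof}

\section{Background material}\label{app.background}

In this appendix, we recall the stabilizer formalism \cite{Got1,Got2} and prove two elementary lemmas. Up to phases, Pauli operators on $N$ qudits correspond to vectors of $V^N$. Two of them commute exactly when their vectors are orthogonal for the symplectic form, and $\perp$ always refers to this form. A stabilizer state is the normalized projector onto a joint eigenspace of the Pauli operators in a subspace $\St\subset\St^\perp$. Its entropy in base $q$ is $N-\dim\St$, and the maximally mixed state corresponds to $\St=\{0\}$.

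A uniformly random Clifford gate acts on $\St$ by a uniformly random symplectic map of the coordinates concerned. Measuring a qudit in the computational basis acts, whatever the outcome, by
\begin{equation}\label{e.measure}
\St\mapsto(\St\cap L^\perp)+L,
\end{equation}
where $L$ is a fixed line in the copy of $V$ associated with this qudit. Each operation thus replaces $\St$ by its image under a linear relation, which is the identity on the other qudits. The relation is a graph for a gate. It is $L\times L$ for a measurement, because a line is its own orthogonal in $V$.

\begin{lemma}\label{l.stability}
Adding measurements at the first or the last step of the circuit cannot increase the final entropy. Inserting or deleting one operation anywhere changes it by at most four.
\end{lemma}

\begin{proof}
The map \eqref{e.measure} does not decrease the dimension: if $\St\not\subset L^\perp$, then $L\not\subset\St$. This handles the last step. At the first step, further measurements enlarge $\St$, and linear relations preserve inclusions.

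The subspaces just before and just after an operation contain a common subspace of codimension at most four in each. For a gate, take the vectors that vanish on its two qudits. For a measurement, take $\St\cap L^\perp$. Applying a linear relation to a nested pair of subspaces does not increase the codimension of one in the other, so the second claim follows.
\end{proof}

\begin{lemma}\label{l.duality}
For every $A\in\Sp(V^2)$ and all subspaces $U_1,U_2,U_3\subset V$,
\[
\out(U_1,U_2,U_3)^\perp=\out(U_1^\perp,U_2^\perp,U_3^\perp).
\]
\end{lemma}

\begin{proof}
Let $X=A(U_1\oplus U_2)+U_3\oplus0$. Then $\out(U_1,U_2,U_3)=\{v\mid(0,v)\in X\}$, and the orthogonal of this subspace is the projection of $X^\perp$ onto the second factor. Since $A$ is symplectic, $X^\perp=A(U_1^\perp\oplus U_2^\perp)\cap(U_3^\perp\oplus V)$. Its projection is $\out(U_1^\perp,U_2^\perp,U_3^\perp)$ by \eqref{e.out}.
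\end{proof}

\end{document}
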